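# Lattice gases with prescribed flux that violate the entropy condition in two and more space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** An asymmetric exclusion process with local rates and Bernoulli invariant measures is expected to converge, under the Euler scaling, to the entropy solution of a scalar conservation law. We show that this expectation is false in every space dimension $d\ge2$. For every polynomial flux that vanishes at the densities $0$ and $1$ and whose values do not lie on a line, we construct a translation invariant, finite-range, elliptic lattice gas with that flux for which convergence fails. The rates do not depend on the scaling parameter, the initial profile may be smooth and bounded away from $0$ and $1$, and all the components of the flux may be uniformly concave. The dynamics superposes two-point entropy stable fluxes acting at two different distances. We prove that disturbances enter a region of low density more slowly than the entropy solution requires.

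## 1. Introduction

We are concerned with the microscopic derivation of the Cauchy problem

$$\partial_t\rho+\nabla\cdot j(\rho)=0\quad\text{in }\mathbb R^d\times(0,\infty),\qquad \rho(\cdot,0)=\rho_0,\tag{1.1}$$

where the density $\rho$ has values in $[0,1]$ and $j:[0,1]\to\mathbb R^d$ is the flux. Weak solutions of (1.1) are not unique after shocks have formed. Kružkov [10] proved that exactly one of them, the entropy solution, satisfies

$$\partial_t|\rho-k|+\nabla\cdot\big(\operatorname{sgn}(\rho-k)(j(\rho)-j(k))\big)\le0,\qquad\forall k\in[0,1],$$

and that it is a nondecreasing function of $\rho_0$.

The microscopic models are Markov processes $\eta(t)$ on $\{0,1\}^{\mathbb Z^d}$ with generator

$$L\varphi(\eta)=\sum_{x,y}c(x,y,\eta)\,\eta_x(1-\eta_y)\big(\varphi(\eta^{xy})-\varphi(\eta)\big),\tag{1.2}$$

where $\eta^{xy}$ is obtained by exchanging $\eta_x$ and $\eta_y$. We call such a lattice gas *admissible* when:

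- the rates $c\ge0$ are translation invariant, vanish for large $|x-y|$, and depend on finitely many sites;
- $c(x,y,\eta)\ge1$ whenever $|x-y|=1$;
- the Bernoulli product measures $\nu_\rho$, $0\le\rho\le1$, are invariant.

Its flux is

$$j(\rho)=\sum_yy\int c(0,y,\eta)\,\eta_0(1-\eta_y)\,d\nu_\rho,$$

a polynomial that vanishes at $0$ and $1$. Let the variables $\eta_x(0)$ be independent with means $\rho_0(x/N)$. The expected hydrodynamic limit is

$$\pi^N_t(J):=N^{-d}\sum_xJ(x/N)\,\eta_x(Nt)\ \longrightarrow\ \int J(x)\rho(x,t)\,dx\tag{1.3}$$

in probability as $N\to\infty$, for all $J\in C_c(\mathbb R^d)$ and $t>0$, where $\rho$ is the entropy solution.

Quastel and Valkó [14, Section 1], who study this class of models, recall that such a limit is expected in wide generality and has been verified only in special cases. The known proofs for fixed rates rely on attractiveness, that is, on a comparison principle between configurations. Rezakhanlou [15] treated attractive systems with product invariant measures in any dimension. In one dimension, Bahadoran, Guiol, Ravishankar and Saada [1] removed the need for explicit invariant measures, and examples with nonconvex flux are worked out in [2, 16].

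Without attractiveness, the relative entropy method [18, 9] applies as long as the solution is smooth. The compensated compactness method of Fritz and Tóth [4] goes beyond shocks in one dimension, but needs a stirring rate that diverges with $N$. The entropy solution is nevertheless commonly used to describe non-attractive models, see for instance [6]. On the other hand, deterministic approximations that dissipate a single entropy may produce nonclassical shocks when the flux is not convex [7]. We know of no published lattice gas in dimension $d\ge2$ for which (1.3) has been disproved.

Our purpose is to show that (1.3) fails for some admissible lattice gas as soon as $d\ge2$ and the values of $j$ do not lie on a line (Theorem 4.1). Hence no assumption on the flux alone can imply (1.3), unless it forces the flux to keep a fixed direction. In particular, uniform concavity of every component is not sufficient.

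The construction borrows from the design of entropy stable schemes [17, 11]. Particles jump between two blocks of sites at a rate given by a divided difference of a potential. A discrete chain rule then makes the Bernoulli measures invariant, whatever the distance between the blocks. We use this freedom to carry part of the flux by long jumps that cannot enter an empty region backwards. This slows down the invasion of the vacuum without changing the flux.

It remains to replace the vacuum by a positive density. We couple the process with a stationary one. The discrepancies then multiply at a rate proportional to the local density of the stationary process, and we bound this density along all Lipschitz paths at once by a chaining argument, which converges when $d\ge2$.

Section 2 defines the lattice gas. Its invariant measures, flux and speed of propagation are studied in Section 3. The main result is proved in Section 4, and examples follow in Section 5. Section 6 contains concluding remarks.

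## 2. Lattice gas formulation

Throughout, $d\ge2$, $\chi(\rho)=\rho(1-\rho)$, $a^\pm=\max(\pm a,0)$, and $e_1,\dots,e_d$ is the canonical basis. We fix the following data:

- a polynomial $j:[0,1]\to\mathbb R^d$ with $j(0)=j(1)=0$;
- a unit vector $n\in\mathbb R^d$ and a vector $e_*\in\{\pm e_1,\dots,\pm e_d\}$ with $n\cdot e_*>0$;
- a scalar polynomial $G$ with $G(0)=0$ and $G\ge0$ on $[0,1]$.

We split the flux as $j=\tilde j+\chi G'e_*$ and define the polynomials $H_i$ and the speed $v_G$ by

$$H_i(\rho)=\int_0^\rho\frac{\tilde j_i(r)}{\chi(r)}\,dr,\qquad v_G=\sup_{0<\rho\le1}\frac{-n\cdot\tilde j(\rho)}{\rho}.\tag{2.1}$$

Since $\tilde j(1)=0$, we have $v_G\ge0$. The constants denoted by $C$, and those implied by $O(\cdot)$, depend only on $d$ and on the above data.

### 2.1. Block averages

Let $K$ and $b$ be integers with $b\ge K\ge2$, where $K$ exceeds the degrees of $G$ and of the $H_i$. We use blocks of side $b$, short jumps of length $R$ and long jumps of length $\ell$:

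$$R=Kb,\qquad\ell=KR,\qquad m=b^d\ge R\ge K.\tag{2.2}$$

For $u\in\mathbb Z^d$, let $B_u=u+\{0,\dots,b-1\}^d$ and $\bar\eta_u=m^{-1}\sum_{x\in B_u}\eta_x$.

For a finite set $B$, let $M_l(B)$ be the proportion of its subsets of cardinality $l$ that are fully occupied by $\eta$, with $M_0=1$. Choosing first a point of $B_u$ and then a subset of the remaining points, we obtain

$$\frac1m\sum_{x\in B_u}M_l(B_u\setminus\{x\})=M_l(B_u),\qquad\frac1m\sum_{x\in B_u}\eta_xM_l(B_u\setminus\{x\})=M_{l+1}(B_u).\tag{2.3}$$

### 2.2. Two-point jump rates

Let $H(\rho)=\sum_{k\ge1}h_k\rho^k$ be one of the polynomials $H_i$ or $G$. Its divided difference is

$$a_H(p,q)=\frac{H(q)-H(p)}{q-p}=\sum_kh_k\sum_{l=0}^{k-1}p^lq^{k-1-l}.$$

Let $z\in\mathbb Z^d$ be such that $B_0\cap B_z=\emptyset$. For $x\in B_u$ and $y\in B_{u+z}$, we set

$$a^u_{xy}(\eta)=\sum_kh_k\sum_{l=0}^{k-1}M_l(B_u\setminus\{x\})\,M_{k-1-l}(B_{u+z}\setminus\{y\}).$$

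This function is bounded by $C$ and does not depend on $\eta_x$ or $\eta_y$. Sampling $l$ sites with or without replacement gives the same probabilities up to $O(1/m)$, and changing one site modifies $M_l(B)$ by at most $l/|B|$. Hence

$$|a^u_{xy}(\eta)-a_H(\bar\eta_u,\bar\eta_{u+z})|\le\frac Cm,\tag{2.4a}$$

$$|a^u_{xy}(\eta)-a^u_{xy}(\eta')|\le\frac Cm\sum_{x'\in B_u\cup B_{u+z}}|\eta_{x'}-\eta'_{x'}|.\tag{2.4b}$$

Particles jump forwards or backwards according to the sign of $a^u_{xy}$:

$$A_{H,z}\varphi(\eta)=\sum_u\frac1{m^2}\sum_{x\in B_u,\ y\in B_{u+z}}\Big((a^u_{xy})^+\eta_x(1-\eta_y)+(a^u_{xy})^-\eta_y(1-\eta_x)\Big)\big(\varphi(\eta^{xy})-\varphi(\eta)\big).$$

Let $p=\bar\eta_u$ and $q=\bar\eta_{u+z}$. The total rate of the jumps with index $u$ is $O(p+q)$. By (2.4a), their net forward rate is $F_H(p,q)+O((p+q)/m)$, where

$$F_H(p,q)=a_H(p,q)^+p(1-q)-a_H(p,q)^-q(1-p).\tag{2.5}$$

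**Remark 2.1.** The two-point flux (2.5) is consistent with $\chi H'$. The inequality $\log r\le r-1$ gives

$$\Big(\log\frac q{1-q}-\log\frac p{1-p}\Big)F_H(p,q)\le H(q)-H(p),$$

so it is entropy stable in the sense of Tadmor [17] for the entropy of the Bernoulli measures. Two-point fluxes at several distances are combined in [11], and nearest-neighbor rates with the same telescoping structure appear in [5, 14].

### 2.3. Generator

Let $S_z\varphi(\eta)=\sum_x\big(\varphi(\eta^{x,x+z})-\varphi(\eta)\big)$ denote the stirring along $z$. The lattice gas is defined by

$$L=\sum_{i=1}^dS_{e_i}+\frac{\sqrt K}R\sum_{i=1}^dS_{Re_i}+\frac1R\sum_{i=1}^dA_{H_i,Re_i}+\frac1\ell A_{G,\ell e_*}.\tag{2.6}$$

The parameters $K$ and $b$ will be fixed in Theorem 3.2, independently of $N$.

The rates are bounded and of finite range, so the following standard facts apply [12, Chapter I and Section IV.4]. The process is well defined. A probability measure $\nu$ is invariant if and only if $\int L\varphi\,d\nu=0$ for every local function $\varphi$. In that case, the local functions form a core for the generator in $L^2(\nu)$.

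## 3. Properties of the lattice gas

### 3.1. Invariant measures and flux

**Theorem 3.1 (admissibility).** *The lattice gas (2.6) is admissible and its flux is $j$.*

*Proof.* The generator has the form (1.2), and the first two conditions of admissibility hold by construction. The stirring terms preserve $\nu_\rho$ and carry no flux.

By (2.3), we have the discrete chain rule

$$\begin{aligned}\frac1{m^2}\sum_{x,y}a^u_{xy}(\eta_y-\eta_x)&=\sum_kh_k\sum_{l=0}^{k-1}\big(M_l(B_u)M_{k-l}(B_{u+z})-M_{l+1}(B_u)M_{k-1-l}(B_{u+z})\big)\\&=\hat H_{u+z}-\hat H_u,\end{aligned}$$

where $\hat H_u=\sum_kh_kM_k(B_u)$. Let $\varphi$ be local and let $Q$ be a large cube centered at the origin. The change of variables $\eta\mapsto\eta^{xy}$ preserves both $\nu_\rho$ and $a^u_{xy}$, so that

$$\int A_{H,z}\varphi\,d\nu_\rho=\sum_{u\in Q}\int\frac{\varphi}{m^2}\sum_{x,y}a^u_{xy}(\eta_y-\eta_x)\,d\nu_\rho=\int\varphi\sum_{u\in Q}(\hat H_{u+z}-\hat H_u)\,d\nu_\rho.$$

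The last sum has mean zero and telescopes to terms located near the boundary of $Q$. These are independent of $\varphi$, so the integral vanishes.

Finally, $a^u_{xy}$ has mean $H'(\rho)$ under $\nu_\rho$ and is independent of $(\eta_x,\eta_y)$, while the average of $y-x$ is $z$. The flux of $A_{H,z}$ is thus $\chi H'z$, and that of $L$ is $\tilde j+\chi G'e_*=j$. $\square$

### 3.2. Weighted mass

Let $x_0\in\mathbb Z^d$ and $\theta\ge1$, and assume that

$$K\ge\max(\theta^4,\mathrm e^\theta).\tag{3.1}$$

Set $\kappa=1/(K\ell)$. By a *weight* we mean a function

$$w_x=\psi(x)\,\mathrm e^{-g(x)},\qquad\psi(x)=\frac1{1+\exp\big(\theta\,n\cdot(x-x_0)/\ell\big)},$$

where $g$ is $2\kappa$-Lipschitz and $g(x)\ge\kappa|x-x_0|$.

Let $\alpha_x=1-\psi(x)\in(0,1)$. The gradient of $\log\psi$ is $-\theta\alpha_xn/\ell$ and its Hessian is bounded by $\theta^2/\ell^2$. For $|y-x|\le2dR$, Taylor's formula gives

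$$w_y-w_x=-\frac\theta\ell\,\alpha_xw_x\,n\cdot(y-x)+O\Big(\frac{\theta^2|y-x|}{K\ell}\Big)w_x.\tag{3.2}$$

In this range, both $w_y-w_x$ and $\alpha_yw_y-\alpha_xw_x$ are $O(\theta/K)w_x$. At the scale of the long jumps, we have

$$w_{x+\ell e_*}\le Cw_x,\qquad w_y\le C\mathrm e^\theta w_x\quad\text{for }|y-x|\le\ell+2dR.\tag{3.3}$$

The first of these bounds holds because $\psi$ decreases along $e_*$.

For a configuration $\zeta$, define

$$\Phi_1(\zeta)=\sum_xw_x\zeta_x,\qquad\Phi_2(\zeta)=\sum_uw_u\bar\zeta_u^{\,2},\qquad\Phi=\Phi_1+\frac{\Phi_2}K.$$

From (3.2) we deduce

$$\Phi_2\le\sum_uw_u\bar\zeta_u\le(1+C\theta/K)\Phi_1.\tag{3.4}$$

Moreover, changing $\zeta$ at one site $x$ modifies each of the three functions by at most $Cw_x$.

**Lemma 3.1 (growth of the weighted mass).** *There is a constant $C_0$, depending only on $d$ and on the data of Section 2, such that under (3.1) every weight satisfies*

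$$L\Phi\le\frac{\theta v_G+C_0}\ell\,\Phi.$$

*Proof.* We write $P_u=\bar\zeta_u$ and $\mathcal V=\sum_i\sum_uw_u(P_{u+Re_i}-P_u)^2$.

*Stirring.* Let $c_z\le1$ be the coefficient of $S_z$ in (2.6), so that $c_z|z|\le\sqrt K$, and let $\Delta_zw_x=w_{x+z}+w_{x-z}-2w_x$. By (3.2) and (3.1),

$$c_z\Delta_zw_x\le\frac{C\theta^2}{\sqrt K\,\ell}\,w_x\le\frac C\ell\,w_x.$$

We have $S_z\Phi_1=\sum_x\zeta_x\Delta_zw_x$ and $S_zP_u=\Delta_zP_u$. One exchange modifies $P_u$ by at most $1/m$, and only if it involves a site of $B_u$ and a particle. Hence

$$\begin{aligned}S_z(P_u^2)&\le2P_u\Delta_zP_u+\frac{2P_u+P_{u+z}+P_{u-z}}m\\&\le\Delta_z(P^2)_u-(P_{u+z}-P_u)^2+\frac{2P_u+P_{u+z}+P_{u-z}}m.\end{aligned}$$

We multiply by $c_zw_u/K$, sum by parts, and use (3.4) and $Km\ge\ell$. The total contribution of the stirring terms to $L\Phi$ is at most

$$\frac C\ell\Phi_1-\frac{\sqrt K}\ell\mathcal V.\tag{3.5}$$

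*Action of the jumps on $\Phi_2$.* We have

$$A_{H,z}\Phi_2\le C\sum_u(w_u+w_{u+z})(P_u+P_{u+z}).$$

The short jumps thus contribute at most $C\Phi_1/(KR)$ to $L\Phi_2/K$. By (3.3), the long jumps contribute at most $C\mathrm e^\theta\Phi_1/(K\ell)$. Both terms are bounded by $C\Phi_1/\ell$.

*Action of the long jumps on $\Phi_1$.* Let $z=\ell e_*$. By (3.2) and the first bound in (3.3), a jump with index $u$ increases $\Phi_1$ by at most $Cw_u$, whatever its direction. The forward jumps have total rate at most $CP_u$.

For the backward jumps we use the sign of $G$. Since $a_G(0,q)=G(q)/q\ge0$, estimate (2.4a) gives $(a^u_{xy})^-\le CP_u+C/m$. Their total rate is therefore at most $CP_u+CP_{u+z}/m$. As $m\ge\mathrm e^\theta$, we obtain

$$\frac1\ell A_{G,z}\Phi_1\le\frac C\ell\Big(1+\frac{\mathrm e^\theta}m\Big)\Phi_1\le\frac C\ell\Phi_1.$$

*Action of the short jumps on $\Phi_1$.* Let $z=Re_i$, $x\in B_u$ and $y\in B_{u+z}$. Then $y-x=Re_i+O(b)$, and (3.2) expanded at the point $u$ gives

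$$w_y-w_x=-\frac\theta K\alpha_uw_un_i+O\Big(\frac{\theta^2}{K^2}\Big)w_u.$$

Using the total and net rates computed in Section 2.2, we obtain

$$\frac1RA_{H_i,z}\Phi_1\le-\frac\theta\ell\sum_u\alpha_uw_un_iF_{H_i}(P_u,P_{u+z})+\frac C\ell\Big(\frac{\theta^2}K+\frac\theta m\Big)\Phi_1.\tag{3.6}$$

By (2.5), $F_{H_i}(p,q)=pX(p,q)-qY(p,q)$ with Lipschitz functions $X$ and $Y$, and $F_{H_i}(p,p)=\tilde j_i(p)$. Consequently,

$$F_{H_i}(p,q)=\tilde j_i(p)-Y(0,0)(q-p)+O\big((p+q)|q-p|\big).$$

We insert this expansion in (3.6), sum over $i$, and estimate its three terms. For the first one, (2.1) and (3.4) give

$$-\frac\theta\ell\sum_u\alpha_uw_u\,n\cdot\tilde j(P_u)\le\frac{\theta v_G}\ell\sum_uw_uP_u\le\frac{\theta v_G+C\theta^2/K}\ell\,\Phi_1.$$

For the second one, a summation by parts gives $\sum_u\alpha_uw_u(P_{u+z}-P_u)=O(\theta/K)\Phi_1$, so it contributes at most $C\theta^2\Phi_1/(K\ell)$. By Young's inequality and (3.4), the third one contributes at most

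$$\frac{\sqrt K}\ell\mathcal V+\frac{C\theta^2}{\sqrt K\,\ell}\Phi_1.$$

The term in $\mathcal V$ is cancelled by (3.5). By (3.1), every remaining term other than $\theta v_G\Phi_1/\ell$ is at most $C\Phi_1/\ell$. Since $\Phi_1\le\Phi$, the lemma follows. $\square$

### 3.3. Coupling

We run two copies $\eta$ and $\xi$ of the process under the following coupling, whose generator is denoted by $\tilde L$. Every exchange of the stirring terms is applied to both copies. Every forward or backward jump $(u,x,y)$ of the other terms is performed jointly at the smaller of its two rates, and by one copy alone at the excess rate. The discrepancies form a configuration $\zeta_x=|\eta_x-\xi_x|$.

For an integer $r\ge1$ and $y\in\mathbb R^d$, we introduce the local density

$$s_r(y,\xi)=r^{-d}\sum_x\omega\Big(\frac{x-y}r\Big)\xi_x,\qquad\omega(y)=\prod_{i=1}^d(1-|y_i|)^+.$$

The coefficients of this average add up to one. The next result shows that, where $\xi$ is dilute, the discrepancies behave like a third copy of the process.

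**Lemma 3.2 (dynamics of the discrepancies).** *Under (3.1), there is $\Lambda\ge1$, which depends on $\theta$ and $K$ but not on $b$, such that for every weight*

$$\tilde L\big(\Phi(\zeta)\big)\le(L\Phi)(\zeta)+\frac\Lambda\ell\sum_xw_x\zeta_x\,s_{4\ell}(x,\xi).$$

*Proof.* The stirring terms act on $\zeta$ in the same way under $\tilde L$ and under $L$. Consider one of the operators $A_{H,z}$ and one index $u$, and set

$$p=\bar\zeta_u+\bar\zeta_{u+z},\qquad q=\bar\xi_u+\bar\xi_{u+z}.$$

The configurations $\eta$ and $\zeta$ coincide wherever $\xi$ vanishes. Writing $a$ for $a^u_{xy}$, we thus infer from (2.4b) that

$$|a(\eta)-a(\xi)|\le Cp,\qquad|a(\eta)-a(\zeta)|\le Cq,\qquad|a(\xi)-a(\zeta)|\le C(p+q).$$

For each pair $(x,y)\in B_u\times B_{u+z}$, we compare the transitions of $\zeta$ under the coupling with its transitions under $A_{H,z}$. There are four cases.

1. $\xi_x=\xi_y=0$. Only $\eta$ may jump, which turns $\zeta$ into $\zeta^{xy}$. The two rates differ by at most $Cq(\zeta_x+\zeta_y)$.
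2. $\zeta_x=\zeta_y=0$ and case 1 does not hold. Then $A_{H,z}$ leaves $\zeta$ unchanged, while the coupling changes it at a rate at most $Cp$. The proportion of such pairs is at most $q$.
3. $\xi_x\zeta_y=1$ or $\xi_y\zeta_x=1$. All the rates are bounded, and the proportion of such pairs is at most $pq$.
4. None of the above holds. Then $\xi=\zeta=1$ at one of the two sites and $\xi=\zeta=0$ at the other, so $\eta$ vanishes at both. Only $\xi$ may jump, which turns $\zeta$ into $\zeta^{xy}$. The two rates differ by at most $C(p+q)$, and the proportion of such pairs is at most $\min(p,q)$.

After averaging over the pairs, the total difference between the rates is at most $Cpq$. Each transition modifies $\zeta$ at no more than two sites of $B_u\cup B_{u+z}$. The index $u$ therefore produces an error of at most $C(w_u+w_{u+z})pq$.

For every $x\in B_u\cup B_{u+z}$, we have $w_u+w_{u+z}\le C\mathrm e^\theta w_x$. Moreover, both blocks lie within distance $2\ell$ of $x$ in the maximum norm, so that

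$$q\le\frac{(8\ell)^d}m\,s_{4\ell}(x,\xi)=(8K^2)^ds_{4\ell}(x,\xi).$$

We expand $p=m^{-1}\sum_{x\in B_u\cup B_{u+z}}\zeta_x$ and sum over $u$. Each site occurs for $2m$ values of $u$, and the coefficient of $A_{H,z}$ in (2.6) is at most $K/\ell$. This gives the result with $\Lambda=C\mathrm e^\theta K^{2d+1}$. $\square$

### 3.4. Density along Lipschitz paths

The discrepancies could take advantage of exceptional regions where $\xi$ is dense. We now show that no path of bounded speed spends much time in such regions. Estimates of this type are obtained in [8] for independent random walks. We use instead the Feynman–Kac bound [9, Appendix 1] together with chaining [3].

**Lemma 3.3 (uniform density bound).** *For every $V\ge1$, there are $\ell_0$ and $c>0$, depending only on $d$ and $V$, with the following property. Let $\ell\ge\ell_0$, $T>16\ell$, $x_0\in\mathbb Z^d$, and let $\xi(t)$ be the process (2.6) started from $\nu_\delta$. With probability at least $1-c^{-1}\mathrm e^{-c\sqrt T}$, every $V$-Lipschitz path $\gamma:[0,T]\to\mathbb R^d$ with $|\gamma_T-x_0|\le VT$ satisfies*

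$$\int_0^Ts_{4\ell}(\gamma_t,\xi(t))\,dt\le8^d\big(\delta+4\ell^{-1/4}\big)T.$$

*Proof.* The positive constants $C_V$ and $c_V$ below depend only on $d$ and $V$.

*Comparison of two consecutive scales.* Let $|y-y'|_\infty\le(4V+1)r$ and

$$W(\xi)=s_r(y,\xi)-s_{2r}(y',\xi)=\sum_x\mu_x\xi_x.$$

The coefficients satisfy $\sum\mu_x=0$ and $\sum\mu_x^2\le2r^{-d}$, and they are supported in a cube of side at most $C_Vr$. Let $\sigma$ solve $-\Delta\sigma=\mu$ for the graph Laplacian of this cube. A summation by parts and the discrete Poincaré inequality give

$$W=\sum_{\{x,x'\}}(\sigma_x-\sigma_{x'})(\xi_x-\xi_{x'}),\qquad\sum_{\{x,x'\}}(\sigma_x-\sigma_{x'})^2\le C_Vr^{2-d}\le C_V,\tag{3.7}$$

where the sums run over the nearest-neighbor bonds of the cube. The last inequality uses $d\ge2$.

Let $\varphi$ be local and let $\|\cdot\|$ denote the norm of $L^2(\nu_\delta)$. Put $S=\sum_iS_{e_i}$ and $\varphi^{xx'}(\xi)=\varphi(\xi^{xx'})$. The Dirichlet form of $S$ is

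$$\mathcal D(\varphi)=-\int\varphi S\varphi\,d\nu_\delta=\frac12\sum_{\{x,x'\}}\|\varphi^{xx'}-\varphi\|^2,$$

the sum being now over all the bonds of $\mathbb Z^d$. By symmetry,

$$\Big|\int(\xi_x-\xi_{x'})\varphi^2d\nu_\delta\Big|=\frac12\Big|\int(\xi_x-\xi_{x'})\big(\varphi^2-(\varphi^{xx'})^2\big)d\nu_\delta\Big|\le\|\varphi\|\,\|\varphi^{xx'}-\varphi\|.$$

The Markov generator $L-S$ preserves $\nu_\delta$, hence $\int\varphi(L-S)\varphi\,d\nu_\delta\le0$. Together with (3.7), this yields, for $\beta>0$,

$$\int\varphi\,(L+\beta W)\varphi\,d\nu_\delta\le-\mathcal D(\varphi)+C_V\beta\|\varphi\|\mathcal D(\varphi)^{1/2}\le C_V\beta^2\|\varphi\|^2.$$

As the local functions form a core, the norm of $\mathrm e^{t(L+\beta W)}$ on $L^2(\nu_\delta)$ is at most $\mathrm e^{C_V\beta^2t}$.

Now let $y$ and $y'$ be deterministic, piecewise constant functions of time, and let $W_t$ be the associated potential. Applying the Feynman–Kac formula on each time interval, we get

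$$\mathbb E\exp\Big(\beta\int_0^TW_t(\xi(t))\,dt\Big)\le\mathrm e^{C_V\beta^2T}.$$

Markov's inequality with the optimal $\beta$ then gives

$$\mathbb P\Big(\int_0^TW_t(\xi(t))\,dt>r^{-1/4}T\Big)\le\exp\big(-c_VT/\sqrt r\big).\tag{3.8}$$

*Discretization of the paths.* Let $r_k=2^{k+4}\ell$ for $k\ge0$, and let $k_*$ be the first index such that $r_{k_*}\ge T$. For $k<k_*$, we cut $[0,T]$ into intervals of length $r_k/(8V)$, the last one being possibly shorter. On each interval, we let $\gamma^k$ be a point of $(r_k/8)\mathbb Z^d$ closest to the position of $\gamma$ at the left endpoint. We also set $\gamma^{k_*}\equiv x_0$. Since $\gamma$ stays within distance $2VT$ of $x_0$, we have for $k<k_*$

$$|\gamma_t-\gamma^k_t|_\infty\le r_k/4,\qquad|\gamma^k_t-\gamma^{k+1}_t|_\infty\le(4V+1)r_k.$$

There are at most $(C_VT/r_k)^d$ choices for the first value of $\gamma^k$, and at most $5^d$ for each following one. The number of possible pairs $(\gamma^k,\gamma^{k+1})$ is thus at most $\exp(C_VT/r_k)$.

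We choose $\ell_0$ so that $C_V/r\le c_V/(2\sqrt r)$ for $r\ge\ell_0$. By (3.8) and a union bound, outside an event of probability at most $\exp(-c_V\sqrt T/2)$, all these pairs satisfy

$$\int_0^T\big(s_{r_k}(\gamma^k_t,\xi(t))-s_{r_{k+1}}(\gamma^{k+1}_t,\xi(t))\big)dt\le r_k^{-1/4}T.\tag{3.9}$$

At the last scale $r=r_{k_*}$, Jensen's inequality, stationarity and Hoeffding's lemma give

$$\mathbb E\exp\Big(\frac\beta T\int_0^T\big(s_r(x_0,\xi(t))-\delta\big)dt\Big)\le\exp\big(\beta^2r^{-d}/8\big).$$

The time average of $s_r(x_0,\xi(t))$ is therefore at most $\delta+r^{-1/4}$, outside an event of probability at most $\exp(-2r^{d-1/2})\le\exp(-2\sqrt T)$.

We add this bound to the $k_*\le\log_2T$ inequalities (3.9). Since $\sum_kr_k^{-1/4}\le4\ell^{-1/4}$, we obtain

$$\int_0^Ts_{r_0}(\gamma^0_t,\xi(t))\,dt\le\big(\delta+4\ell^{-1/4}\big)T$$

for all the paths, with the stated probability. Finally, $r_0=16\ell$ and $|\gamma_t-\gamma^0_t|_\infty\le4\ell$ imply $s_{4\ell}(\gamma_t,\cdot)\le8^ds_{r_0}(\gamma_t^0,\cdot)$. $\square$

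### 3.5. Speed of propagation

**Theorem 3.2 (slow invasion of a dilute state).** *For every $v>v_G$, one can choose $K$, $b$ and positive constants $\delta_0$, $c_1$, $C_1$ such that the following holds for the process (2.6). Let $0\le\delta\le\delta_0$, let $\xi(0)$ have law $\nu_\delta$, and let $\eta(0)$ be any random configuration that agrees with $\xi(0)$ on $\{n\cdot x<0\}$. Then, under the coupling of Section 3.3,*

$$\mathbb P\big(\eta_{x_0}(T)\ne\xi_{x_0}(T)\big)\le C_1\mathrm e^{-c_1\sqrt T}\qquad\text{whenever }T>0\text{ and }n\cdot x_0\le-vT.$$

*Proof.* We fix the parameters in the following order.

1. Choose $\theta\ge1$ with $\theta(v-v_G)\ge C_0+2$.
2. Choose $K$ as in Section 2.1 and satisfying (3.1). This determines $\Lambda$.
3. Set $V=\Lambda K$ and $\delta_0=1/(2\cdot8^d\Lambda)$.
4. Choose $b\ge K$ so large that $\ell\ge\ell_0$ and $4\ell^{-1/4}\le\delta_0$.

We put $\lambda=\Lambda/\ell=\kappa V$. Up to increasing $C_1$, we may assume that $T>16\ell$.

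The error term of Lemma 3.2 will be absorbed by a weight that depends on the past of $\xi$. Define

$$U(x,t)=\sup_\gamma\Big(\lambda\int_0^ts_{4\ell}(\gamma_\tau,\xi(\tau))\,d\tau-\kappa|\gamma_t-x|\Big),$$

where $\gamma$ ranges over the $V$-Lipschitz paths on $[0,t]$. By continuity, the supremum may be restricted to a countable set, so $U$ is adapted. It is nonnegative, $\kappa$-Lipschitz in $x$, and zero at $t=0$. For $t<t'$, we claim that

$$\lambda\int_t^{t'}s_{4\ell}(x,\xi(\tau))\,d\tau\le U(x,t')-U(x,t)\le2\lambda(t'-t).\tag{3.10}$$

The upper bound follows by restricting a path to $[0,t]$. For the lower bound, we extend a path by moving towards $x$ at speed $V$ and then staying at $x$. During the motion, the penalty decreases at the rate $\kappa V=\lambda\ge\lambda s_{4\ell}(x,\xi)$. After it, the integral term increases at the rate $\lambda s_{4\ell}(x,\xi)$. This proves (3.10).

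At each time, the function

$$w_x(t)=\psi(x)\exp\big(-\kappa|x-x_0|-U(x,t)\big)$$

is a weight. By (3.10), it is Lipschitz in time, and $\partial_tw_x\le-\lambda s_{4\ell}(x,\xi(t))\,w_x$ for almost every $t$. Let

$$Z_t=\sum_xw_x(t)\,\varphi_x(t),\qquad\varphi_x=\zeta_x+\bar\zeta_x^{\,2}/K,$$

be the corresponding value of $\Phi(\zeta(t))$. Each $\varphi_x$ is a local function of $(\eta,\xi)$, and $w_x(t)\le\mathrm e^{-\kappa|x-x_0|}$ is summable. Dynkin's formula and an integration by parts in time show that $Z_t$ is a martingale plus the time integral of $\sum_x(w_x\tilde L\varphi_x+\varphi_x\partial_tw_x)$. By Lemma 3.2, the inequality $\varphi_x\ge\zeta_x$, and Lemma 3.1,

$$\sum_x\big(w_x\tilde L\varphi_x+\varphi_x\partial_tw_x\big)\le(L\Phi)(\zeta)\le\frac{\theta v_G+C_0}\ell\,Z_t.$$

Initially, the discrepancies lie in $\{n\cdot x\ge0\}$, where $\psi(x)\le\mathrm e^{-\theta vT/\ell}$. By (3.4), we thus have $Z_0\le C\kappa^{-d}\mathrm e^{-\theta vT/\ell}$. Gronwall's lemma and the choice of $\theta$ give

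$$\mathbb EZ_T\le C\kappa^{-d}\mathrm e^{-2T/\ell}.\tag{3.11}$$

In the definition of $U(x_0,T)$, the paths with $|\gamma_T-x_0|>VT$ give negative values. On the event of Lemma 3.3, we therefore have

$$U(x_0,T)\le\lambda\,8^d\cdot2\delta_0T=T/\ell.$$

If in addition $\zeta_{x_0}(T)=1$, then $Z_T\ge\frac12\mathrm e^{-T/\ell}$. Markov's inequality and (3.11) yield

$$\mathbb P\big(\zeta_{x_0}(T)=1\big)\le C\kappa^{-d}\mathrm e^{-T/\ell}+c^{-1}\mathrm e^{-c\sqrt T},$$

and the theorem follows. $\square$

## 4. Failure of the hydrodynamic limit

We compare the speed $v_G$ with the speed at which entropy solutions invade the vacuum in the direction $-n$, namely

$$v_*=\sup_{0<\rho\le1}\frac{-f(\rho)}\rho,\qquad f=n\cdot j.$$

**Lemma 4.1 (choice of the direction and of the potential).** *If the values of $j$ do not lie on a line, one can choose $n$, $e_*$ and $G$ as in Section 2 so that $v_G<v_*$.*

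*Proof.* There is a unit vector $n$ orthogonal to $j'(0)$ such that $f\not\equiv0$, for otherwise $j$ would take its values in $\mathbb Rj'(0)$. Replacing $n$ by $-n$ if necessary, we may assume that $f$ is negative somewhere.

The polynomial $-f(\rho)/\rho$ then vanishes at $0$ and $1$ and has the maximum $v_*>0$. Let $k\ge1$ be an integer such that all its maximizers are larger than $1/(k+1)$. We take any $e_*$ with $n\cdot e_*>0$ and $G=\varepsilon\rho(1-\rho)^k$ with $\varepsilon>0$. Then

$$\frac{-n\cdot\tilde j(\rho)}\rho=\frac{-f(\rho)}\rho+\varepsilon\,(n\cdot e_*)(1-\rho)^k\big(1-(k+1)\rho\big).$$

The last term is negative on $(1/(k+1),1)$, and both terms vanish at $1$. On $[0,1/(k+1)]$, the maximum of the first term is smaller than $v_*$. For small $\varepsilon$, the right-hand side is thus smaller than $v_*$ on the whole compact interval $[0,1]$. $\square$

**Theorem 4.1 (violation of the entropy condition).** *Let $d\ge2$ and let $j:[0,1]\to\mathbb R^d$ be a polynomial with $j(0)=j(1)=0$ whose values do not lie on a line. There exist an admissible lattice gas with flux $j$, a unit vector $n$, densities $0<\delta_0<\rho_*<1$ and speeds $0<v<v_1$ with the following property.*

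*Let $0\le\delta\le\delta_0$, $D\ge0$, and let $\rho_0:\mathbb R^d\to[\delta,1]$ be a measurable function with*

$$\rho_0=\delta\ \text{ on }\{n\cdot x<0\},\qquad\rho_0\ge\rho_*\ \text{ on }\{n\cdot x>D\}.$$

*Let $\rho$ be the entropy solution of (1.1), and let the $\eta_x(0)$ be independent with means $\rho_0(x/N)$. Let $t>D/(v_1-v)$, and let $J\ge0$ be a nonzero continuous function with compact support in the slab $\{D-v_1t<n\cdot x<-vt\}$. Then, as $N\to\infty$,*

$$\pi^N_t(J)\longrightarrow\delta\int J\,dx\quad\text{in probability, whereas}\quad\int J\,\rho(\cdot,t)\,dx>\delta\int J\,dx.$$

*In particular, (1.3) fails along every subsequence for some smooth profiles with values in a compact subset of $(0,1)$.*

*Proof.* Take $n$, $e_*$ and $G$ from Lemma 4.1, and fix $v_G<v<v_1<v_*$. Theorem 3.2 provides a lattice gas and a density $\delta_0$. By Theorem 3.1, this lattice gas is admissible with flux $j$.

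Choose $\rho_*\in(0,1)$ with $f(\rho_*)<-v_1\rho_*$. We decrease $\delta_0$ so that $\delta_0<\rho_*$ and

$$f(\rho_*)-f(\delta)<-v_1(\rho_*-\delta),\qquad0\le\delta\le\delta_0.\tag{4.1}$$

We first consider the particle system. Let $\xi(0)$ equal $\eta(0)$ on $\{n\cdot x<0\}$, and complete it with independent Bernoulli variables of mean $\delta$. Then $\xi(Nt)$ has law $\nu_\delta$, so $N^{-d}\sum_xJ(x/N)\xi_x(Nt)$ converges in probability to $\delta\int J$. Theorem 3.2 with $T=Nt$ applies at every site where $J(x/N)\ne0$. The difference between this sum and $\pi^N_t(J)$ therefore tends to zero in $L^1$.

We now turn to the entropy solution. By the comparison principle [10], $\rho$ is bounded from below by the planar entropy solution with data $\delta$ on $\{n\cdot x<D\}$ and $\rho_*$ on $\{n\cdot x>D\}$. By the formula for scalar Riemann problems [13], the value of the latter at almost every $x$ minimizes

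$$r\mapsto f(r)-yr\quad\text{over }[\delta,\rho_*],\qquad y=(n\cdot x-D)/t.$$

If $y>-v_1$, then (4.1) gives $f(\rho_*)-y\rho_*<f(\delta)-y\delta$, so $\delta$ is not a minimizer. Hence $\rho(\cdot,t)>\delta$ almost everywhere in the slab.

The last assertion follows by taking $\delta>0$, $D>0$ and a smooth profile with values in $[\delta,\rho_*]$. $\square$

**Remark 4.1.** The assumption on the values of $j$ is used only through Lemma 4.1. The conclusion of Theorem 4.1 holds for any data of Section 2 and any speeds such that $v_G<v<v_1<v_*$.

## 5. Examples

### 5.1. Flux with uniformly concave components

Consider

$$j(\rho)=\rho(1-\rho)\,(1,\ 2+\rho,\ 1,\dots,1).$$

Every component satisfies $j_i''\le-2$ on $[0,1]$. For the oblique direction $n=(5,-2,0,\dots,0)/\sqrt{29}$, we find

$$f(\rho)=\frac{\rho(1-\rho)(1-2\rho)}{\sqrt{29}},\qquad v_*=\frac1{8\sqrt{29}},$$

the supremum being attained at $\rho=3/4$. With $e_*=e_1$ and $G=\chi/5$, we get $n\cdot\tilde j\equiv0$, so that $v_G=0$.

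For every $v>0$, there is thus an admissible lattice gas with this flux in which a sufficiently dilute half-space $\{n\cdot x<0\}$ is invaded at speed at most $v$, whatever the configuration on the other side. In contrast, the entropy solution with density $3/4$ on the other side invades it at a speed close to $v_*$.

### 5.2. Fluxes with a fixed direction

Some fluxes with values on a line are covered as well. Indeed, the construction of $G$ in Lemma 4.1 only requires that $-f(\rho)/\rho$ attain its maximum neither at $0$ nor at $1$. This is the case for $j=\rho^2(1-\rho)e_1$ with $n=-e_1$. It is also the case, with $n=e_1$, for the cubic flux $j=\rho(1-\rho)(1-2\rho)e_1$ considered in [14]. By Remark 4.1, both are fluxes of admissible lattice gases that violate (1.3), in every dimension $d\ge2$.

## 6. Concluding remarks

Locality, ellipticity and invariance of the Bernoulli measures do not force a lattice gas in dimension $d\ge2$ to select the entropy solution. Every flux whose values do not lie on a line admits a counterexample. The proof separates the flux, which depends on the sum of the two-point contributions, from the speed of invasion, which depends on the distances at which they act. A general hydrodynamic limit beyond shocks must therefore involve further information on the rates.

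We have not identified the actual limit of these systems, nor proved that it exists. Theorem 3.2 suggests that it contains nonclassical shocks in the sense of [7], with a kinetic relation that depends on the rates. The range of the jumps is finite but large, and we do not know whether the same failure occurs for $d\ge2$ with nearest-neighbor jumps only.

## References

[1] C. Bahadoran, H. Guiol, K. Ravishankar, E. Saada, Euler hydrodynamics of one-dimensional attractive particle systems, Ann. Probab. 34 (2006) 1339–1369.

[2] M. Balázs, A. L. Nagy, B. Tóth, I. Tóth, Coexistence of shocks and rarefaction fans: complex phase diagram of a simple hyperbolic particle system, arXiv:1601.02161 (2016).

[3] R. M. Dudley, The sizes of compact subsets of Hilbert space and continuity of Gaussian processes, J. Funct. Anal. 1 (1967) 290–330.

[4] J. Fritz, B. Tóth, Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas, Comm. Math. Phys. 249 (2004) 1–27.

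[5] P. Gonçalves, C. Landim, C. Toninelli, Hydrodynamic limit for a particle system with degenerate rates, Ann. Inst. H. Poincaré Probab. Statist. 45 (2009) 887–909.

[6] J. S. Hager, J. Krug, V. Popkov, G. M. Schütz, Minimal current phase and universal boundary layers in driven diffusive systems, Phys. Rev. E 63 (2001) 056110.

[7] B. T. Hayes, P. G. LeFloch, Non-classical shocks and kinetic relations: scalar conservation laws, Arch. Rational Mech. Anal. 139 (1997) 1–56.

[8] H. Kesten, V. Sidoravicius, The spread of a rumor or infection in a moving population, Ann. Probab. 33 (2005) 2402–2462.

[9] C. Kipnis, C. Landim, Scaling Limits of Interacting Particle Systems, Springer, 1999.

[10] S. N. Kružkov, First order quasilinear equations in several independent variables, Math. USSR Sb. 10 (1970) 217–243.

[11] P. G. LeFloch, J.-M. Mercier, C. Rohde, Fully discrete, entropy conservative schemes of arbitrary order, SIAM J. Numer. Anal. 40 (2002) 1968–1992.

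[12] T. M. Liggett, Interacting Particle Systems, Springer, 1985.

[13] S. Osher, Riemann solvers, the entropy condition, and difference approximations, SIAM J. Numer. Anal. 21 (1984) 217–235.

[14] J. Quastel, B. Valkó, Diffusivity of lattice gases, Arch. Rational Mech. Anal. 210 (2013) 269–320; arXiv:1211.3716.

[15] F. Rezakhanlou, Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$, Comm. Math. Phys. 140 (1991) 417–448.

[16] E. Saada, F. Sau, A. Shapira, Hydrodynamic limit of the directed exclusion process, arXiv:2604.08154 (2026).

[17] E. Tadmor, The numerical viscosity of entropy stable schemes for systems of conservation laws. I, Math. Comp. 49 (1987) 91–103.

[18] H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg–Landau models, Lett. Math. Phys. 22 (1991) 63–80.
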